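\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\RR{\mathcal{R}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title[Sharp estimates for degenerate fractional equations]{Sharp gradient estimates for degenerate fractional equations with arbitrary exterior data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $s\in(1/2,1)$, $\gamma>0$ and bounded $f$, we prove that every viscosity solution of $|Du|^\gamma\Delta^su=f$ is locally $C^{1,\alpha}$ with the optimal exponent $\alpha=(2s-1)/(1+\gamma)$. This removes the uniqueness hypothesis from a theorem of Ara\'ujo, dos Prazeres and Topp. The result holds for all symmetric measurable kernels comparable to that of $\Delta^s$. For $f=0$ and every $s\in(0,1)$, we show that the optimal regularity is $C^{1,s}$. The main tool is a sharp inequality for two subsolutions with disjoint supports, obtained by splitting the paths of a L\'evy process. It also gives the conjectured value $s$ for the fractional Alt--Caffarelli--Friedman exponent.
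\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The regularity theory of Caffarelli and Silvestre \cite{CS} applies to nonlocal equations whose diffusion has comparable strength at all points. When the strength depends on the gradient of the solution, the equation may say nothing on the critical set, which is not known in advance. The basic model is
\begin{equation}\label{eq}
|Du|^\gamma\Delta^su=f\quad\text{in }\Omega\subset\R^N,
\end{equation}
where $\gamma>0$, $f$ is bounded, and
\[
\Delta^su(x)=C_{N,s}\,\mathrm{P.V.}\int_{\R^N}\frac{u(y)-u(x)}{|x-y|^{N+2s}}\,dy .
\]
Solutions are taken in the space $L^1_{2s}$, with norm $\int_{\R^N}|u(y)|(1+|y|^{N+2s})^{-1}dy$.

For the second-order equation $|Du|^\gamma\Delta u=f$, Imbert and Silvestre \cite{IS} proved $C^{1,\alpha}$ estimates, and the optimal exponent $1/(1+\gamma)$ was reached in \cite{ART}. These results rest on a cancellation: solutions of $|Du|^\gamma\Delta u=0$ are harmonic.

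The cancellation fails for $s<1$. A function that is constant in $\Omega$ solves
\begin{equation}\label{eqhom}
\Delta^su=0\quad\text{in }\Omega\cap\{Du\neq0\}
\end{equation}
whatever its values outside, and solutions of the obstacle problem with zero obstacle solve \eqref{eqhom} too. Following \cite{APT}, we call solutions of \eqref{eqhom} \emph{degenerate $s$-harmonic functions}.

Earlier work deals with this difficulty in three ways. Dos Prazeres and Topp \cite{DPT} proved that solutions of \eqref{eq} are Lipschitz for $s>1/2$, and $C^{1,\alpha}$ when $s$ is close to $1$; see \cite{FRZ,WJ} for other degeneracy laws in that regime. Ara\'ujo, dos Prazeres and Topp \cite[Theorem 1]{APT} obtained the exponent $(2s-1)/(1+\gamma)$ for all $s>1/2$, assuming that \eqref{eqhom} has only one solution with the given exterior datum. They showed that this assumption fails for simple data, and posed the case of general data as their main open problem. More recently, Ara\'ujo and Sobral \cite{AS} proved gradient H\"older estimates for \eqref{eqhom} with $s>1/2$; see also \cite{STU}. As far as we know, the optimal exponent for general data had not been determined for either \eqref{eq} or \eqref{eqhom}.

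Our first theorem solves the problem posed in \cite{APT}, with no loss in the exponent.

\begin{theorem}\label{main1}
Let $s\in(\frac12,1)$, $\gamma>0$, and let $f$ be bounded. Every viscosity solution $u\in C(\overline B_1)\cap L^1_{2s}$ of \eqref{eq} in $B_1$ satisfies
\begin{equation}\label{mainest}
\|u\|_{C^{1,\alpha}(B_{1/2})}\le C\Big(\|u\|_{L^\infty(B_1)}+\|u\|_{L^1_{2s}}+\sup_{B_1}|f|^{\frac1{1+\gamma}}\Big)
\end{equation}
with $C=C(N,s,\gamma)$ and
\[
\alpha=\frac{2s-1}{1+\gamma}.
\]
\end{theorem}

Theorem \ref{general} below is more general. It gives the same exponent for every linear operator whose kernel is symmetric and comparable to $|z|^{-N-2s}$, with no smoothness or homogeneity. It also gives a $C^{1,\alpha}$ estimate for fully nonlinear operators, with a possibly smaller exponent.

Our second theorem concerns the homogeneous equation. It includes the range $s\le1/2$.

\begin{theorem}\label{main2}
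Let $s\in(0,1)$, and let $u\in C(\overline B_1)\cap L^1_{2s}$ be degenerate $s$-harmonic in $B_1$. Then
\[
\|u\|_{C^{1,s}(B_{1/2})}\le C(N,s)\big(\|u\|_{L^\infty(B_1)}+\|u\|_{L^1_{2s}}\big).
\]
\end{theorem}

Neither exponent can be improved. Theorem \ref{main2} also shows how much of the cancellation survives. Since $1+s>2s$, the function $\Delta^su$ is continuous, so it vanishes on the closure of $\{Du\ne0\}$. Thus a degenerate $s$-harmonic function is $s$-harmonic unless it is constant on some ball.

Both theorems come from one estimate. If $u$ is a $C^1$ solution of \eqref{eqhom}, then $v_1=(\partial_eu)^+$ and $v_2=(\partial_eu)^-$ are subsolutions with disjoint positivity sets. Theorem \ref{twophase} states that any such pair, once normalized, satisfies
\begin{equation}\label{introtwo}
v_2(y)\int_{B_{1/2}}\frac{v_1(x)}{|x-y|^{N+2s}}\,dx\le C .
\end{equation}
So the two phases cannot both be much larger than $r^s$ at scale $r$. This forces our blow-up limits to be monotone in every direction, hence one-dimensional. The Alt--Caffarelli--Friedman formula \cite{ACF} plays this role in local problems with patches of zero gradient \cite{CSSh}. Its fractional version \cite{TVZ} involves an exponent $\nu_s^{ACF}\le s$, conjectured to equal $s$; see \cite[Section 1.1]{TTV}. We know of no earlier proof of this conjecture, and we deduce it from \eqref{introtwo} in Corollary \ref{cones}.

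Two questions remain open here. We do not know the optimal exponent for fully nonlinear operators and general exterior data; ours may be smaller than the one given in \cite{APT} under the uniqueness hypothesis. We also do not prove that the constants stay bounded as $s\uparrow1$.

Section \ref{secprelim} fixes the setting and contains the Lipschitz estimates, which rely on a lemma proved in the Appendix. Inequality \eqref{introtwo} is established in Section \ref{sectwo}. Section \ref{sechom} contains a Liouville theorem and the proof of Theorem \ref{main2}. The examples showing optimality are in Section \ref{secex}, and Theorem \ref{main1} is proved in Section \ref{secreg}.

\section{Preliminaries}\label{secprelim}

Fix $s\in(0,1)$ and $0<\lambda\le\Lambda$. A constant is \emph{universal} if it depends only on $N,s,\lambda,\Lambda$. Set
\[
d\nu=\frac{dz}{|z|^{N+2s}},\qquad \delta_xu(z)=\frac{u(x+z)+u(x-z)}2-u(x),\qquad P(t)=\Lambda t^+-\lambda t^- .
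\]
An \emph{elliptic operator} is a map $Iu(x)=F(\delta_xu)$, where $F:L^1(\nu)\to\R$ satisfies
\begin{equation}\label{ell}
F(0)=0,\qquad F(a)-F(b)\le\int P(a-b)\,d\nu .
\end{equation}
We call it \emph{linear}, and write $L$, if $F(a)=\int aK\,dz$ for an even measurable kernel with $\lambda\le|z|^{N+2s}K(z)\le\Lambda$. The operators $\inf_i\sup_jL_{ij}$ of \cite{APT} are elliptic.

If $v=Au(x_0+r\,\cdot)+\ell$, with $A,r>0$ and $\ell$ affine, then $Ar^{2s}(Iu)(x_0+r\,\cdot)=\tilde Iv$ for another elliptic operator $\tilde I$, which is linear if $I$ is. Since $\delta_x\ell=0$, we let operators act on \emph{admissible} functions, meaning sums of an affine function and a function in $L^1_{2s}$.

\begin{definition}
Let $\Omega,G\subset\R^N$ be open. An admissible $u\in C(\Omega)$ satisfies $Iu\ge h(x,Du)$ in $\Omega\cap\{Du\in G\}$ if
\begin{equation}\label{visc}
F\big(\mathbf 1_{B_\rho}\delta_x\varphi+\mathbf 1_{B_\rho^c}\delta_xu\big)\ge h(x,D\varphi(x))
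\end{equation}
whenever a smooth $\varphi$ touches $u$ from above at $x$ in $B_\rho(x)\subset\Omega$, and $D\varphi(x)\in G$. The opposite inequality is defined with test functions from below. We call $u$ degenerate $I$-harmonic in $\Omega$ if $Iu=0$ in $\Omega\cap\{Du\ne0\}$.
\end{definition}

A viscosity solution of $|Du|^\gamma Iu=f$, in the sense of \cite{APT} or \cite{DPT}, satisfies $|Iu|\le(\sup|f|)|Du|^{-\gamma}$ in $\{Du\ne0\}$. We use nothing more about it. We need three standard facts.

\smallskip
\noindent\textbf{(P1)} \emph{If \eqref{visc} holds for all small $\rho$, then $\delta_xu\in L^1(\nu)$ and $Iu(x)\ge h(x,D\varphi(x))$ classically} (cf.\ \cite[Lemma 3.3]{CS}). Indeed, the arguments of $F$ decrease to $\delta_xu$ as $\rho\downarrow0$, and \eqref{ell} bounds their negative parts in $L^1(\nu)$.

\smallskip
\noindent\textbf{(P2)} \emph{A sequence $F_k$ satisfying \eqref{ell} has a pointwise convergent subsequence, whose limit is linear if the $F_k$ are. Along it, viscosity inequalities pass to the limit when the solutions converge locally uniformly and in $L^1_{2s}$.} The first statement holds because the $F_k$ are $\Lambda$-Lipschitz on a separable space. For the second, a strict contact point is a limit of contact points, and the corresponding arguments in \eqref{visc} converge in $L^1(\nu)$.

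\smallskip
\noindent\textbf{(P3)} \emph{For linear $L$, $v\in C(\Omega)\cap L^1_{2s}$ and $f\in C(\Omega)$, the inequality $Lv\ge f$ holds in $\Omega$ in the viscosity sense if and only if it holds in distributions.} Mollification and (P2) give the ``if'' part. For the converse, cut $v$ off and take sup-convolutions. They satisfy the inequality almost everywhere by (P1), up to an error tending to zero. Being semiconvex, they satisfy it in distributions by Tonelli's theorem.

\smallskip
The next lemma is a form of the Ishii--Lions method; compare \cite{BCCI,DPT}.

\begin{lemma}\label{IL}
Let $\sigma\in[0,2s)$, $H\ge1$, $\mu\in[0,1]$ and $\kappa\in(0,1]$, with $\kappa<2s+(1-s)\mu$. Put $G=\{|p|>\frac1{16}\}$ if $\kappa<1$, and $G=\{\frac1{16}<|p|<\frac12\}$ if $\kappa=1$. There is $\varepsilon>0$, depending only on these parameters and universal constants, with the following property. Suppose that $v\in C(\R^N)$ is admissible and
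\begin{enumerate}
\item[(a)] $|v(x)-v(y)|\le H|x-y|^\mu(1+|x|)^\sigma$ for $0<|x-y|\le1$;
\item[(b)] $f_1\le Iv\le f_2$ in $B_{3/4}\cap\{Dv\in G\}$, where $f_2(y)-f_1(x)\le H|x-y|^\mu$ for $x\neq y$;
\item[(c)] $\osc_{B_{3/4}}v\le\varepsilon$.
\end{enumerate}
Then $|v(x)-v(y)|\le\frac14|x-y|^\kappa$ for $x,y\in B_{1/2}$.
\end{lemma}

Part (i) of the following consequence is essentially in \cite{DPT}. Part (ii) raises the exponent in steps, as in \cite{BT}.

\begin{proposition}\label{lip}
\emph{(i)} Let $s>1/2$, $\sigma\in[0,2s)$ and $q\in\R^N$. Suppose that $v\in C(\R^N)$, $|v|\le H(1+|x|)^\sigma$, and $|Iv|\le1+|Dv+q|^{-\gamma}$ in $B_1\cap\{Dv\ne-q\}$. Then $\Lip(v;B_{1/2})\le C$, where $C$ depends only on $H$, $\sigma$ and universal constants.

\emph{(ii)} Let $s\in(0,1)$, and let $u$ be degenerate $s$-harmonic in $B_1$, with $\|u\|_{L^\infty(B_1)}+\|u\|_{L^1_{2s}}\le1$. Then $\Lip(u;B_R)\le C(N,s,R)$ for every $R<1$.
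\end{proposition}

\begin{proof}
(i) Take $\mu=0$ and $\kappa=1$. For $A_0\ge1$, the annuli $A_0G$ and $100A_0G$ are more than $2$ apart. Hence $\dist(-q,AG)\ge1$ for some $A\in\{A_0,100A_0\}$, and $|Iv|\le2$ in $B_1\cap\{Dv\in AG\}$. If $A_0$ is large, Lemma \ref{IL} applies to $v/A$.

(ii) Let $\chi\in C_c^\infty(B_1)$ equal $1$ on $B_{2\rho}(x_0)$. Then
\begin{equation}\label{cut}
\Delta^s(\chi u)=-\Delta^s((1-\chi)u)\quad\text{in }B_\rho(x_0)\cap\{D(\chi u)\ne0\}.
\end{equation}
Every derivative of the right-hand side is bounded in $B_\rho(x_0)$, independently of $u$. Suppose interior $C^\mu$ bounds are known for some $\mu\in[0,1)$, as they are for $\mu=0$. Lemma \ref{IL}, applied to a small multiple of $(\chi u)(x_0+\rho\,\cdot)$, gives interior $C^{0,\kappa}$ bounds with $\kappa=\min\{1,\mu+s\}$. We reach $\kappa=1$ in finitely many steps.
\end{proof}

\section{A two-phase inequality}\label{sectwo}

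Throughout this section $L$ is linear, with kernel $K$. Our goal is the following estimate.

\begin{theorem}\label{twophase}
Let $v_1,v_2\in C(\R^N)$ be nonnegative, with $v_1v_2=0$ in $B_1$. Suppose that
\[
\|v_i\|_{L^\infty(B_1)}+\|v_i\|_{L^1_{2s}}\le1,\qquad Lv_i\ge-1\quad\text{in }B_1\cap\{v_i>0\}.
\]
Then \eqref{introtwo} holds, with a universal $C$, at every $y\in B_{1/2}$ with $v_2(y)>0$.
\end{theorem}

If $|Lv|\le M$ in $B_1\cap\{v\ne0\}$, then $Lv^\pm\ge-M$ in $B_1\cap\{v^\pm>0\}$. Indeed, $Lv^+=Lv+Lv^-$, and $Lv^-\ge0$ in the open set $\{v>0\}$. We shall mostly apply the theorem to such pairs.

Let $(X_t)_{t\ge0}$ be the L\'evy process with generator $L$, with $X_0=0$ and right-continuous paths with left limits. Its jumps form a Poisson point process of intensity $dt\,K(\xi)d\xi$; see \cite{B}. For an open set $A$, put
\[
\tau_A^x=\inf\{t\ge0:x+X_t\notin A\},\qquad p_A(t,x)=\PP(\tau^x_A>t),
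\]
\[
\phi_A(x)=\E[\tau_A^x\wedge1]=\int_0^1p_A(t,x)\,dt .
\]

The proof of the next lemma is modelled on the classical splitting of a random walk at its minimum, which underlies the Sparre Andersen and Wiener--Hopf identities; see \cite[Chapter VI]{B} and \cite{GS}. For two arbitrary disjoint sets a splitting time need not exist, but there is still at most one.

\begin{lemma}[Splitting inequality]\label{split}
If $A_1,A_2\subset\R^N$ are disjoint open sets and $y\in A_2$, then
\[
\phi_{A_2}(y)\int_{\R^N}\phi_{A_1}(y+\xi)K(\xi)\,d\xi\le2 .
\]
\end{lemma}

\begin{proof}
We may take $y=0$. Fix $T>0$, and call $t\in(0,T)$ a \emph{splitting time} of the path if
\begin{align}
X_{t'}-X_{t-}&\in A_1\quad\text{for all }t'\in[t,T],\label{fwd}\\
X_{t-}-X_{t'-}&\in A_2\quad\text{for all }t'\in(0,t].\label{bwd}
\end{align}
Suppose $t_1<t_2$ are both splitting times. Letting $t'\uparrow t_2$ in \eqref{fwd} for $t_1$ gives $X_{t_2-}-X_{t_1-}\in\overline A_1$. Taking $t'=t_1$ in \eqref{bwd} for $t_2$ gives $X_{t_2-}-X_{t_1-}\in A_2$. But $\overline A_1\cap A_2=\emptyset$. So each path has at most one splitting time.

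We compute the expected number of jumps occurring at a splitting time by Mecke's formula \cite[Theorem 4.1]{LP}. It states that
\[
\E\sum_{a\in\Pi}\Phi(a,\Pi)=\int\E\,\Phi(a,\Pi\cup\{a\})\,n(da)
\]
for a Poisson process $\Pi$ of diffuse intensity $n$ and measurable $\Phi\ge0$. Adding the jump $(t,\xi)$ turns $X$ into $X+\xi\mathbf 1_{[t,\infty)}$. Therefore
\[
\int_0^T\!\!\int_{\R^N}\PP\big(t\text{ is a splitting time of }X+\xi\mathbf 1_{[t,\infty)}\big)K(\xi)\,d\xi\,dt\le1 .
\]
For fixed $t$ we have $X_t=X_{t-}$ almost surely. For the modified path, \eqref{fwd} and \eqref{bwd} then read
\[
\xi+X_{t+h}-X_t\in A_1\ \ (0\le h\le T-t),\qquad X_t-X_{(t-h)-}\in A_2\ \ (0\le h<t).
\]
These two events are independent. Moreover, $(X_t-X_{(t-h)-})_{0\le h<t}$ has the law of $(X_h)_{0\le h<t}$, by time reversal \cite[Lemma II.2]{B}. Hence
\[
\int_0^T\!\!\int_{\R^N}p_{A_1}(T-t,\xi)\,p_{A_2}(t,0)\,K(\xi)\,d\xi\,dt\le1 .
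\]
Integrate over $T\in(0,2)$. The pairs $(t,T-t)$ cover $(0,1)^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twophase}]
Multiply $v_i$ by a cutoff supported in $B_1$ and equal to $1$ on $B_{7/8}$. We may then assume that $v_i\in C_c(\R^N)$, $0\le v_i\le1$, and $Lv_i\ge-C$ in $A_i=B_{3/4}\cap\{v_i>0\}$. By Lemma \ref{split}, it suffices to prove that $v_i\le C\phi_{A_i}$ in $B_{1/2}$.

Fix $x\in B_{1/2}$ and $\epsilon>0$. Let $A=B_{2/3}\cap\{v_i>\epsilon\}$, so that $A\Subset A_i$, and let $\tau=\tau_A^x\wedge1$. Dynkin's formula says that
\[
\E\,\zeta(x+X_\tau)=\zeta(x)+\E\int_0^\tau L\zeta(x+X_t)\,dt\qquad\text{for }\zeta\in C_b^2(\R^N).
\]
By (P3), fine enough mollifications $\zeta$ of $v_i$ satisfy $L\zeta\ge-C$ in $A$. They converge uniformly, so
\[
v_i(x)\le\E\,v_i(x+X_\tau)+C\,\E\tau .
\]
Take a smooth $\psi$ with $0\le\psi\le1$, equal to $0$ in $B_{1/2}$ and to $1$ outside $B_{2/3}$. Outside $A$ we have $v_i\le\epsilon+\psi$. Using Dynkin's formula for $\psi$, we get
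\[
\E\,v_i(x+X_\tau)\le\epsilon+\E\,\psi(x+X_\tau)+\PP(\tau_A^x>1)\le\epsilon+C\,\E\tau .
\]
Since $\E\tau\le\phi_{A_i}(x)$, we conclude by letting $\epsilon\to0$.
\end{proof}

\begin{corollary}\label{onephase}
Let $v_1,v_2\in C(\R^N)$ satisfy $v_1v_2=0$ and $Lv_i\ge0$ in $\{v_i>0\}$. If $0\le v_i\le C(1+|x|)^\alpha$ with $0\le\alpha<s$, then $v_1\equiv0$ or $v_2\equiv0$.
\end{corollary}

\begin{proof}
Suppose $v_2(y)>0$. For large $R$, Theorem \ref{twophase} applied to a fixed multiple of $R^{-\alpha}v_i(R\,\cdot)$ gives
\[
v_2(y)\int_{B_{R/2}}\frac{v_1(x)}{|x-y|^{N+2s}}\,dx\le CR^{2\alpha-2s}.
\]
Let $R\to\infty$.
\end{proof}

The next consequence is a fractional Friedland--Hayman inequality. It is not used later.

\begin{corollary}\label{cones}
Let $v_1,v_2\in C(\R^N)$ be nonnegative, nontrivial and homogeneous of degrees $\beta_1,\beta_2\in(0,2s)$. If $v_1v_2=0$ and $Lv_i\ge0$ in $\{v_i>0\}$, then $\beta_1+\beta_2\ge2s$.
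\end{corollary}

\begin{proof}
Normalize $v_1$ and $v_2$. Choose $y\in B_{1/2}$ with $v_2(y)>0$, and a ball $B\Subset B_{1/2}\cap\{v_1>0\}$. Use \eqref{introtwo} at $ry$, integrating only over $rB$. This gives $r^{\beta_1+\beta_2-2s}\le C$ for all $r\in(0,1)$.
\end{proof}

For $\Delta^s$, equality holds for the pair $(x_N^\pm)^s$. The number $\nu_s^{ACF}$ is the infimum of $(\beta_1+\beta_2)/2$ over the positive homogeneous $s$-harmonic functions of complementary circular cones \cite[Section 1.1]{TTV}. Thus $\nu_s^{ACF}=s$.

\section{Degenerate harmonic functions}\label{sechom}

Besides Theorem \ref{main2}, this section proves the Liouville theorem on which Theorem \ref{main1} depends.

\begin{theorem}\label{liouville}
There is a universal $\alpha_0>0$ with the following property. Let $u\in L^1_{2s}$ be locally Lipschitz and degenerate $I$-harmonic in $\R^N$, with $|Du|\le C(1+|x|)^\alpha$ for some $\alpha\in[0,s)$. If $I$ is linear, or if $\alpha<\alpha_0$, then $u$ is affine.
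\end{theorem}

\subsection{Continuity of the gradient}

To use Theorem \ref{twophase} we first need $Du$ to be continuous. For $\Delta^s$ with $s>1/2$, this kind of estimate is due to Ara\'ujo and Sobral \cite{AS}. We need it for all $s$ and all elliptic operators, so we give a proof. It follows the alternative between a degenerate and a nondegenerate regime that is classical for the $p$-Laplacian. Bounds on gradients of Lipschitz functions are meant almost everywhere.

\begin{lemma}\label{alt}
There is a universal $\eta\in(0,\frac14)$ with the following property. Let $u$ be admissible and locally Lipschitz, with $|Du|\le1$ in $B_1$ and $|Du|\le1+\eta|x|^s$ in $\R^N$. Suppose that $Iu=f$ in $B_1\cap\{Du\ne0\}$, with $\Lip(f;B_1)\le\eta$. Then either $|Du|\le1-\eta$ in $B_{1/2}$, or $|Du-e|\le\frac14$ in $B_{1/2}$ for some unit vector $e$.
\end{lemma}

\begin{proof}
Suppose the first alternative fails. Take $\chi\in C_c^\infty(B_{5/8})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. Set $\phi=1+\eta-2\eta\chi$ and
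\[
\Psi_k(x,y)=u(x)-u(y)-\phi(x)|x-y|-k|x-y|^2 .
\]
Some difference quotient of $u$ in $B_{1/2}$ exceeds $1-\eta$. Subdividing the segment gives arbitrarily close pairs with a quotient at least as large. So $\Psi_k$ has a positive maximum over $\overline B_1\times\overline B_1$, at some $(x,y)$. Write $x-y=re_k$, with $r>0$ and $|e_k|=1$.

Since $u(x)-u(y)\le r$, we have $\phi(x)+kr<1$. Hence $x\in B_{5/8}$ and $r<\eta/k$. The test functions furnished by $\Psi_k$ at $y$ and at $x$ have gradients $(\phi(x)+2kr)e_k$ and $(\phi(x)+2kr)e_k+rD\phi(x)$. Both are nonzero for large $k$. With $w(z)=(u(x+z)-u(y+z))/r$, (P1) and \eqref{ell} give
\begin{equation}\label{alt1}
\int P(\delta_0w)\,d\nu\ge\frac{f(x)-f(y)}r\ge-\eta .
\end{equation}

Let $W(z)=\phi(x+z)-w(z)+w(0)-\phi(x)$. Then $W(0)=0$. By maximality, $W\ge0$ on $B_{3/4}-x$, which contains $B_{1/8}$. Since $w(0)>\phi(x)$, we also have
\[
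W\ge1-\eta-w\ge-\eta-\eta(1+|z|)^s\quad\text{in }\R^N .
\]
Thus $\int W^-d\nu\le C\eta$. Now $\delta_0w=\delta_x\phi-\delta_0W$ and $P$ is sublinear, so \eqref{alt1} yields
\[
\lambda\int W^+d\nu\le\eta+\int P(\delta_x\phi)\,d\nu+\Lambda\int W^-d\nu\le C\eta .
\]
As $1-w\le W+\eta$, it follows that
\[
\int_{B_{3/4}}\Big(1-\frac{u(\xi)-u(\xi-re_k)}r\Big)d\xi\le C\eta .
\]
Let $k\to\infty$ along a subsequence with $e_k\to e$. We obtain
\[
\int_{B_{3/4}}|Du-e|^2\le2\int_{B_{3/4}}(1-\partial_eu)\le C\eta .
\]

Put $v=u-e\cdot x$. Since $|Dv|\le2$ in $B_1$, Morrey's inequality gives $\osc_{B_{3/4}}v\le C\eta^{1/(2N)}$. Also $Iv=f$ in $B_1\cap\{|Dv|<\frac12\}$. For small $\eta$, Lemma \ref{IL} with $\mu=\kappa=1$ and $\sigma=s$ gives the second alternative.
\end{proof}

\begin{proposition}\label{small}
There are universal $\alpha_0>0$ and $C$ with the following property. Let $u$ be admissible and locally Lipschitz, with $|Du|\le(1+|x|)^s$ in $\R^N$. If $Iu=f$ in $B_1\cap\{Du\ne0\}$ and $\Lip(f;B_1)\le1$, then $[Du]_{C^{\alpha_0}(B_{1/2})}\le C$.
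\end{proposition}

\begin{proof}
Let $\theta\in(0,\eta]$ be a small universal number, such that $m=1-\theta\ge2^{-s/2}$. Given $x_0\in B_{1/2}$, replace $u$ by $u(x_0+\rho\,\cdot)/(3\rho)$, where $\rho^s=\theta$. Then $|Du|\le1$ in $B_1$, $|Du|\le1+\theta|x|^s$ in $\R^N$, and $\Lip(f;B_1)\le\theta$.

We construct vectors $p_j$, with $p_0=0$ and $|p_{j+1}-p_j|\le2\theta m^j$, such that
\[
u_j(x)=(2/m)^j\big(u(2^{-j}x)-2^{-j}p_j\cdot x\big)
\]
satisfies $|Du_j|\le1$ in $B_1$ and $I_ju_j=f_j$ in $B_1\cap\{Du_j\ne0\}$. Here $I_j$ and $f_j$ are the rescaled data, so $\Lip(f_j;B_1)\le(2^{2s}m)^{-j}\theta\le\eta$.

Suppose $p_0,\dots,p_j$ have been found. Then $|p_j-p_i|\le2(m^i-m^j)$ for $i\le j$. Let $2^{n-1}\le|x|<2^n$, with $n\ge1$. Use the bound on $Du_{j-n}$ if $n\le j$, and the global bound on $Du$ if $n>j$. In both cases
\[
|Du_j(x)|\le1+3(m^{-n}-1)+\theta|x|^s\le1+C\theta|x|^s,
\]
because $m^{-n}-1\le n\theta2^{ns/2}$. We fix $\theta$ with $C\theta\le\eta$, and apply Lemma \ref{alt} to $u_j$.

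In the first alternative, take $p_{j+1}=p_j$. In the second, take $p_{j+1}=p_j+2\theta m^je$. Then, in $B_{1/2}$,
\[
|Du_j-2\theta e|\le(1-2\theta)|Du_j|+2\theta|Du_j-e|\le m .
\]
In this case every test function for $u_j$ in $B_{1/2}$ has its gradient in $\overline B_{1/4}(e)$. So the equation holds there with no restriction on the gradient, and it passes to $u_{j+1}$.

This completes the induction. We have $|Du-p_j|\le m^j$ in $B_{2^{-j}}$ for all $j$. As $x_0$ was arbitrary, the estimate follows with $2^{-\alpha_0}=m$.
\end{proof}

\subsection{Entire solutions}

Let $L$ be linear. Some of our blow-up limits grow too fast to lie in $L^1_{2s}$, so we write the equation in terms of increments. Let $B$ be a ball or $\R^N$. Consider $u\in C^1(\R^N)$ with $|Du|\le C(1+|x|)^s$, and $f\in C^1(B)$. With $\RR=B\cap\{Du\ne0\}$, assume that, in distributions,
\begin{equation}\label{incr}
L\big(u(\cdot+h)-u\big)=f(\cdot+h)-f\quad\text{in }\RR\cap(\RR-h),\ \text{for all }h\in\R^N .
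\end{equation}
By (P3), this holds if $u\in L^1_{2s}$ and $Lu=f$ in $B\cap\{Du\ne0\}$. Dividing by $|h|$ and letting $h\to0$ gives
\begin{equation}\label{diff}
L\partial_eu=\partial_ef\quad\text{in }\RR .
\end{equation}

\begin{lemma}[Absence of gaps]\label{gap}
In this setting, suppose that $v=\partial_eu\ge0$ in $B$, and that
\begin{equation}\label{strict}
\int v(x+z)K(z)\,dz>\partial_ef(x)\quad\text{at every zero $x\in B$ of $v$},
\end{equation}
where the integral may be $+\infty$. Then $Lv\ge\partial_ef$ in $B$. Moreover, if $x$ and $x+te$ lie in $\RR$, so does the segment joining them.
\end{lemma}

\begin{proof}
The viscosity inequality $Lv\ge\partial_ef$ follows from \eqref{diff} where $v>0$, and from \eqref{strict} where $v=0$. By (P3), $\mathfrak m=Lv-\partial_ef$ is a nonnegative measure in $B$.

Let $x,x+te\in\RR$, with $t>0$. Equation \eqref{incr} with $h=te$ says that $\int_0^t\mathfrak m(\cdot+t'e)\,dt'=0$ near $x$. As $\mathfrak m\ge0$, it vanishes in a neighborhood of the segment. There $Lv=\partial_ef$ in the viscosity sense. At a zero of $v$ on the segment, the zero function would touch $v$ from below, and (P1) would contradict \eqref{strict}.
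\end{proof}

\begin{lemma}[One-dimensional profiles]\label{oned}
Let $u$ be as above and nonconstant, and let \eqref{incr} hold with $B=\R^N$ and $f=0$. Suppose that no directional derivative of $u$ changes sign. Then either $\RR=\R^N$, or one of $\pm u$ equals $U(x\cdot e)$, where $|e|=1$, $U'\ge0$ and $\{U'>0\}=(t_0,\infty)$ for some $t_0\in\R$.
\end{lemma}

\begin{proof}
If $Du/|Du|$ took two values $a\ne b$ on $\RR$, then $(a-b)\cdot Du$ would change sign. Hence $u=U(x\cdot e)$ with $U'\ge0$. The function $v=\partial_eu$ is nonnegative and nontrivial, so \eqref{strict} holds. By Lemma \ref{gap}, $\{U'>0\}$ is an interval.

If this interval were bounded, $v$ would attain a positive global maximum at a point of $\RR$. There $Lv<0$, against \eqref{diff} and (P1). So the interval is $\R$ or a half-line. Replacing $(u,e)$ by $(-u,-e)$ if necessary gives the stated form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
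Apply Proposition \ref{small} to a fixed multiple of $R^{-1-\alpha}u(R\,\cdot)$, for $R\ge1$. We get $u\in C^1(\R^N)$ and $[Du]_{C^{\alpha_0}(B_{R/2})}\le CR^{\alpha-\alpha_0}$. This settles the case $\alpha<\alpha_0$.

Now let $I=L$ be linear and $u$ nonconstant. By \eqref{diff} and Corollary \ref{onephase}, applied to $(\partial_eu)^\pm$, no directional derivative changes sign. So Lemma \ref{oned} applies. In its second case, the functions $U'(t_0+x\cdot e)$ and $U'(t_0-x\cdot e)$ contradict Corollary \ref{onephase}, since $K$ is even. Hence $\RR=\R^N$, and $L\partial_eu=0$ in $\R^N$ for all $e$. By Corollary \ref{onephase} again, $\partial_eu-c$ does not change sign for any $c\in\R$. Therefore $\partial_eu$ is constant.
\end{proof}

\subsection{Optimal regularity}

Here $L=\Delta^s$. To reach the exponent $s$ itself, we show that if $|Du|$ is much larger than $r^s$ at distance $r$ from a critical point, then $u$ solves an obstacle problem at that scale. The dichotomy is inspired by \cite{FRS}, and the monotonicity argument in Step 2 below is the usual one for obstacle problems \cite{CSS,CRS}.

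We use the optimal regularity for the fractional obstacle problem \cite{CSS}, in the local form of \cite[Corollary 1.3]{RTW}: if $\min\{-\Delta^sz,\,z-\phi\}=0$ in $B_2$, then
\begin{equation}\label{obst}
\|z\|_{C^{1,s}(B_1)}\le C(N,s)\big(\|z\|_{L^\infty(\R^N)}+\|\phi\|_{C^3(B_2)}\big).
\end{equation}

\begin{proposition}[Growth at critical points]\label{growth}
Let $u\in C_c^1(\R^N)$ satisfy $|Du|\le1$ and $Du(0)=0$. Suppose that $\Delta^su=f$ in $B_1\cap\{Du\ne0\}$, with $\|Df\|_{C^3(B_1)}\le1$. Then $|Du(x)|\le C(N,s)|x|^s$ in $\R^N$.
\end{proposition}

\begin{proof}
Otherwise there are such pairs $(u_k,f_k)$ for which $\Theta_k(r)=r^{-s}\max_{\overline B_r}|Du_k|$ exceeds $k^2$ somewhere. Let $r_k$ be the largest $r$ with $\Theta_k(r)=k$. Then $r_k^s\le1/k$. Put
\[
w_k(x)=\frac{u_k(r_kx)-u_k(0)}{kr_k^{1+s}},\qquad g_k(x)=\frac{r_k^{s-1}}kf_k(r_kx).
\]
We have $\Delta^sw_k=g_k$ in $\RR_k=B_{1/r_k}\cap\{Dw_k\ne0\}$, and $\|Dg_k\|_{C^3(B_{1/r_k})}\le1/k$. Furthermore,
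\[
w_k(0)=0,\quad Dw_k(0)=0,\quad\max_{\overline B_1}|Dw_k|=1,\quad|Dw_k|\le\max\{1,|x|^s\},
\]
and
\begin{equation}\label{large}
[Dw_k]_{C^s(B_1)}>k .
\end{equation}

\emph{Step 1: the limit.} By Proposition \ref{small}, applied at all scales, a subsequence converges in $C^1_{loc}(\R^N)$ to a nonconstant $w$ with $Dw(0)=0$. Gradients and increments also converge in $L^1_{2s}$. Each compact subset of $\{Dw\ne0\}$ lies in $\RR_k$ for large $k$. So $w$ satisfies \eqref{incr} in $\R^N$ with zero right-hand side.

Apply Theorem \ref{twophase} to a fixed multiple of $(\partial_eu_k)^\pm$, and rescale. At points $y\in B_{1/(2r_k)}$ with $\partial_ew_k(y)<0$, we find
\[
(\partial_ew_k)^-(y)\int_{B_{1/(2r_k)}}\frac{(\partial_ew_k)^+(x)}{|x-y|^{N+2s}}\,dx\le\frac C{k^2}.
\]
By Fatou's lemma, no $\partial_ew$ changes sign. By Lemma \ref{oned}, after an orthogonal change of variables and a change of sign,
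\[
w=U(x_N),\qquad U'\ge0,\qquad\{U'>0\}=(t_0,\infty),\qquad0\le t_0<1 .
\]
In particular, for large $k$,
\begin{equation}\label{top}
\overline B_{10}\cap\{x_N\ge2\}\subset\RR_k .
\end{equation}

\emph{Step 2: a cone of monotonicity.} Let $e$ be a unit vector with $e\cdot e_N\ge\frac12$, and let $v=\partial_ew_k$. Set
\[
\epsilon_k=\frac1k+\|Dw_k-Dw\|_{L^\infty(B_{50})}+\|Dw_k-Dw\|_{L^1_{2s}},
\]
which tends to $0$. Then $v\ge-\epsilon_k$ in $\overline B_{50}$ and $\|v^-\|_{L^1_{2s}}\le\epsilon_k$. For large $k$, also $\int_{B_{10}}v^+\ge c>0$. The constants in this step do not depend on $e$ or $k$.

We claim that $v\ge0$ in $B_{30}$ for large $k$. Take a smooth $\psi$ with $0\le\psi\le1$, equal to $0$ in $B_{30}$ and to $1$ outside $B_{40}$. If the claim fails, $V=v+\epsilon_k\psi$ has a negative minimum over $\overline B_{50}$, at some $x_*\in B_{40}$. Then $v(x_*)<0$, so $x_*\in\RR_k$. By \eqref{diff} and (P1), $\Delta^sV(x_*)\le C\epsilon_k$. On the other hand, $V-V(x_*)\ge v^+$ in $B_{50}$, and $V-V(x_*)\ge-v^-$ elsewhere. Hence $\Delta^sV(x_*)\ge c-C\epsilon_k$, a contradiction.

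It follows that, at any zero of $v$ in $B_{20}$, the integral in \eqref{strict} is at least $c-C\epsilon_k>1/k$. So Lemma \ref{gap} applies to $w_k$ in $B_{20}$, for all these directions $e$.

\emph{Step 3: the obstacle problem.} Let $a=-10e_N$ and $x\in B_2$. The direction $e=(x-a)/|x-a|$ satisfies $e\cdot e_N\ge\frac12$, so $w_k(x)\ge w_k(a)$. By \eqref{top}, $x+8e\in\RR_k$. If $x\notin\RR_k$, Lemma \ref{gap} shows that the segment $[a,x]$ misses $\RR_k$, and so $w_k(x)=w_k(a)$. Taking $x=0$ gives $w_k(a)=0$. Thus
\[
w_k\ge0\ \text{ in }B_2,\qquad B_2\cap\{w_k>0\}\subset\RR_k .
\]
The distribution $T_k=\Delta^sw_k-g_k$ vanishes in $\RR_k$, which contains $B_2(8e_N)$. By Lemma \ref{gap}, $\partial_NT_k\ge0$ in $B_{20}$. Therefore $T_k\le0$ in $B_2$, and $T_k=0$ in $B_2\cap\{w_k>0\}$.

\emph{Step 4: conclusion.} Fix $\chi\in C_c^\infty(B_{21})$ with $\chi=1$ on $B_{20}$. In $B_{10}$, write
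\[
T_k=\Delta^s(\chi w_k)-\tilde g_k,\qquad\tilde g_k=g_k-\Delta^s((1-\chi)w_k).
\]
The gradient of $(1-\chi)w_k$ vanishes in $B_{20}$ and is bounded by $C(1+|x|)^s$. So $D\tilde g_k$ is bounded in $C^3(B_{10})$, uniformly in $k$. Testing $T_k=0$ against a fixed bump function in $B_2(8e_N)$ bounds an average of $\tilde g_k$. Hence $\|\tilde g_k\|_{C^4(B_{10})}\le C$.

Let $\phi_k$ solve $-\Delta^s\phi_k=\tilde g_k$ in $B_{10}$, with $\phi_k=0$ outside. By the maximum principle and interior Schauder estimates, $\phi_k$ is uniformly bounded in $L^\infty(\R^N)\cap C^3(B_2)$. The function $z_k=\chi w_k+\phi_k$ satisfies $\Delta^sz_k=T_k$ in $B_{10}$. By Step 3,
\[
\min\{-\Delta^sz_k,\,z_k-\phi_k\}=0\quad\text{in }B_2,
\]
in distributions and hence in the viscosity sense. Now \eqref{obst} gives $[Dw_k]_{C^s(B_1)}\le C$, which contradicts \eqref{large}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
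Normalize $\|u\|_{L^\infty(B_1)}+\|u\|_{L^1_{2s}}\le1$. By Proposition \ref{lip}(ii), equation \eqref{cut} and Proposition \ref{small}, we have $u\in C^1(B_1)$ with interior bounds. After cutting off, rescaling and covering, it suffices to bound $[Du]_{C^s(B_{1/4})}$ when
\[
u\in C^1_c(\R^N),\quad|Du|\le1,\quad\Delta^su=f\ \text{ in }B_2\cap\{Du\ne0\},\quad\|Df\|_{C^3(B_2)}\le1 .
\]
Let $x,y\in B_{1/4}$ and $d=\min\{\frac14,\dist(x,\{Du=0\})\}$. Then
\[
|Du(\xi)|\le C(d+|\xi-x|)^s\quad\text{for all }\xi\in\R^N .
\]
This is clear if $d=\frac14$. Otherwise it follows from Proposition \ref{growth}, centered at a critical point nearest to $x$.

If $|x-y|\ge d/2$, this bound gives $|Du(x)-Du(y)|\le C|x-y|^s$. If $|x-y|<d/2$, consider $V=d^{-s}\partial_eu(x+d\,\cdot)$ for a unit vector $e$. It satisfies $|V(\xi)|\le C(1+|\xi|)^s$ in $\R^N$ and, by \eqref{diff}, $|\Delta^sV|\le1$ in $B_1$. Lemma \ref{IL}, with $\mu=0$ and $\kappa=\sigma=s$, applies to a small multiple of $V$ and gives the same inequality.
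\end{proof}

\section{Optimality of the exponents}\label{secex}

\noindent\textit{The inhomogeneous equation.} This example appears in \cite{DPT,APT}. Let $\alpha=(2s-1)/(1+\gamma)$ and $u=|x|^{1+\alpha}$. By homogeneity and convexity, $\Delta^su=c|x|^{-\alpha\gamma}$ with $c>0$. So $u$ solves \eqref{eq} with a constant $f$, and it is not $C^{1,\beta}$ for any $\beta>\alpha$.

\medskip
\noindent\textit{The homogeneous equation.} Choose $\zeta\in C_c^\infty((2,3))$ with $\int\zeta(y)y^{-1}dy=0$ and $\int\zeta(y)y^{-2}dy=1$. Set $U(t)=(t(t-1))^s\zeta(t)$ for $t\notin(0,1)$, and
\[
U(t)=\frac{\sin\pi s}\pi\,(t(1-t))^s\int\frac{\zeta(y)}{y-t}\,dy\quad\text{for }t\in(0,1).
\]
This is the Poisson formula for the interval, so $U$ is $s$-harmonic in $(0,1)$. Moreover, $U=0$ on $(-\infty,0]$, and $U(t)=\frac{\sin\pi s}\pi t^{1+s}+O(t^{2+s})$ as $t\downarrow0$. Thus $u(x)=U(x_N)$ is bounded and degenerate $s$-harmonic in $B_1$. It is not $C^{1,\beta}$ near the origin for any $\beta>s$.

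\section{Local $C^{1,\alpha}$ estimates}\label{secreg}

Theorem \ref{main1} is the case $I=\Delta^s$ of the following result.

\begin{theorem}\label{general}
Let $s\in(\frac12,1)$, $\gamma>0$ and $0<\alpha\le\frac{2s-1}{1+\gamma}$. Let $I$ be an elliptic operator, and assume that $I$ is linear or that $\alpha<\alpha_0$. If $f$ is bounded, every viscosity solution $u\in C(\overline B_1)\cap L^1_{2s}$ of $|Du|^\gamma Iu=f$ in $B_1$ satisfies \eqref{mainest}, with $C=C(N,s,\lambda,\Lambda,\gamma,\alpha)$.
\end{theorem}

We deduce it from Theorem \ref{liouville} by a blow-up argument in the style of Serra \cite{S}. Note that $\alpha<2s-1<s$. This is why the Liouville theorem covers every $\gamma>0$.

\begin{proof}
Divide $u$ by the quantity in parentheses in \eqref{mainest}. Then multiply it by a cutoff supported in $B_1$ and equal to $1$ on $B_{7/8}$. We are reduced to functions $u\in C_c(\R^N)$ with $|u|\le1$ and
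\begin{equation}\label{class}
|Iu|\le C_0\big(1+|Du|^{-\gamma}\big)\quad\text{in }B_{3/4}\cap\{Du\ne0\},
\end{equation}
where $C_0$ is universal. Let
\[
E(u;x,r)=\min_{\ell\text{ affine}}\|u-\ell\|_{L^\infty(B_r(x))}.
\]
By Campanato's characterization of $C^{1,\alpha}$, it suffices to prove that $E(u;x,r)\le Cr^{1+\alpha}$ for all $x\in B_{5/8}$ and $r>0$.

Suppose this fails. Then there are such $u_k$ and $I_k$, and points $x_k\in B_{5/8}$, for which $r^{-1-\alpha}E(u_k;x_k,r)$ exceeds $k$ at some $r$. This function of $r$ is continuous and at most $r^{-1-\alpha}$. So there is a largest $r_k$ at which it equals $k$, and $r_k\le k^{-1/(1+\alpha)}$. Let $\ell_k$ attain $E(u_k;x_k,r_k)$, and put
\[
v_k(x)=\frac{(u_k-\ell_k)(x_k+r_kx)}{kr_k^{1+\alpha}},\qquad q_k=\frac{D\ell_k}{kr_k^\alpha}.
\]
Then
\[
\|v_k\|_{L^\infty(B_1)}=E(v_k;0,1)=1,\qquad E(v_k;0,R)\le R^{1+\alpha}\quad\text{for }R\ge1 .
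\]
Best affine approximations of $v_k$ on $B_{2^j}$ and $B_{2^{j+1}}$ differ by at most $C2^{j(1+\alpha)}$ on $B_{2^j}$. Hence they differ by at most $C2^n2^{j\alpha}$ on $B_{2^n}$, for $n>j$. Summing over $j$ gives
\begin{equation}\label{grow}
|v_k(x)|\le C(1+|x|)^{1+\alpha}\quad\text{in }\R^N .
\end{equation}

Rescale \eqref{class}, and use that $\alpha(1+\gamma)\le2s-1$. In $B_{1/(8r_k)}\cap\{Dv_k\ne-q_k\}$ we obtain
\begin{equation}\label{resc}
\begin{split}
|\tilde I_kv_k|&\le\frac{C_0}k\,r_k^{2s-1-\alpha}\Big(1+(kr_k^\alpha)^{-\gamma}|Dv_k+q_k|^{-\gamma}\Big)\\
&\le\frac{C_0}k\big(1+|Dv_k+q_k|^{-\gamma}\big).
\end{split}
\end{equation}
Fix $R\ge1$. For large $k$, Proposition \ref{lip}(i) applies to $R^{-1-\alpha}v_k(R\,\cdot)$, with $\sigma=1+\alpha<2s$. It gives $\Lip(v_k;B_{R/2})\le CR^\alpha$, with $C$ independent of $k$ and $R$. So a subsequence converges to some $v$ locally uniformly and, by \eqref{grow}, in $L^1_{2s}$. The limit satisfies
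\[
|Dv|\le C(1+|x|)^\alpha,\qquad E(v;0,1)=1 .
\]

By (P2), we may assume that $\tilde I_k$ converges to an elliptic operator $I_\infty$, which is linear if the $I_k$ are. We may also assume that $q_k\to q\in\R^N$ or $|q_k|\to\infty$. We now pass to the limit in \eqref{resc}. In the first case, $v+q\cdot x$ is degenerate $I_\infty$-harmonic in $\R^N$. In the second case, $I_\infty v=0$ in $\R^N$, so $v$ itself is degenerate $I_\infty$-harmonic. In both cases Theorem \ref{liouville} shows that $v$ is affine. This contradicts $E(v;0,1)=1$.
\end{proof}

\appendix
\section{The Ishii--Lions lemma}

We prove Lemma \ref{IL}. Choose $\beta\in(0,1)$ such that
\begin{equation}\label{beta}
\kappa-2s+\tfrac{N+1}2\beta<(1-s)\mu .
\end{equation}
Let $\omega(t)=t-t^{1+\beta}/8$, so that $\frac12\le\omega'\le1$ on $[0,2]$. Put $\Phi(h)=\omega(|h|)^\kappa$. Suppose that $v(x_0)-v(y_0)>\frac14|x_0-y_0|^\kappa$ for some $x_0,y_0\in B_{1/2}$. Then
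\[
\Psi(x,y)=v(x)-v(y)-\tfrac14\Phi(x-y)-|x-x_0|^2
\]
has a positive maximum over $\overline B_{3/4}\times\overline B_{3/4}$, at some $(x,y)$. Write $h=x-y=re$, with $r>0$ and $|e|=1$. By (c),
\[
\tfrac14(r/2)^\kappa+|x-x_0|^2\le\varepsilon .
\]
So $r\to0$ as $\varepsilon\to0$, and $x,y\in B_{5/8}$ for small $\varepsilon$.

The test gradients at $y$ and $x$ are $p=\frac\kappa4\omega(r)^{\kappa-1}\omega'(r)e$ and $p+2(x-x_0)$. As $\varepsilon\to0$, their lengths tend to $\frac14$ if $\kappa=1$, and to $\infty$ if $\kappa<1$. So both lie in $G$ for small $\varepsilon$. With $d=\delta_xv-\delta_yv$, hypothesis (b), (P1) and \eqref{ell} give
\begin{equation}\label{A1}
\lambda\int d^-d\nu\le\Lambda\int d^+d\nu+Hr^\mu .
\end{equation}

Comparing $\Psi(x,y)$ with $\Psi(x\pm z,y\pm z)$ gives $d(z)\le|z|^2$ for $|z|\le\frac18$. By (a), $d(z)\le Cr^\mu(1+|z|)^\sigma$ for all $z$. Splitting the integral at $|z|=r^{\mu/2}/8$, we get
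\begin{equation}\label{A2}
\int d^+d\nu\le Cr^{(1-s)\mu}.
\end{equation}

To bound $d^-$ from below, let $c_0>0$ be small and consider
\[
S=\{te+z':\ r/4\le t\le r/2,\ z'\perp e,\ |z'|\le c_0r^{1+\beta/2}\}.
\]
Then $\nu(S)\ge cr^{-2s+(N-1)\beta/2}$. For $z\in S$ we have $|h\pm z|\le r\pm t+c_0^2r^{1+\beta}$. Also $\omega''\le-cr^{\beta-1}$ on $[r/2,3r/2]$. So, if $c_0$ is small enough,
\[
\tfrac12\big(\omega(|h+z|)+\omega(|h-z|)\big)\le\omega(r)-cr^{1+\beta}.
\]
By concavity of $t\mapsto t^\kappa$, this implies $\delta_h\Phi(z)\le-cr^{\kappa+\beta}$. Now compare $\Psi(x,y)$ with $\Psi(x\pm z,y)$ and $\Psi(x,y\pm z)$. Since $\kappa+\beta<2$, for small $r$ we obtain
\[
d(z)\le\tfrac12\delta_h\Phi(z)+|z|^2\le-cr^{\kappa+\beta}\quad\text{on }S .
\]
Together with \eqref{A1} and \eqref{A2}, this gives
\[
r^{\kappa-2s+(N+1)\beta/2}\le Cr^{(1-s)\mu}.
\]
By \eqref{beta}, this is false when $\varepsilon$, and hence $r$, is small. \qed

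\end{document}
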